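\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bK}{\mathbb K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}{\int^{\prime}\!}
\renewcommand{\Re}{\operatorname{Re}}

\title[Norm approximation with three-body interactions]{Norm approximation for Bose gases with three-body interactions up to the Gross--Pitaevskii regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

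\begin{document}

\begin{abstract}
We prove a norm approximation for the dynamics of $N$ bosons in $\R^3$ with the three-body potential $N^{6\beta-2}V(N^\beta\,\cdot)$, for smooth condensates and all $0<\beta\le1/2$. The known range was $\beta<1/6$. For $\beta<1/2$ the wave function is described by a modified quintic Hartree equation and Bogoliubov's equation. In the Gross--Pitaevskii regime $\beta=1/2$ the approximation also contains a three-body Jastrow factor, which cannot be removed, and a septic correction to the condensate equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The defocusing quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_t\varphi=-\Delta\varphi+b|\varphi|^4\varphi
\end{equation}
is energy-critical on $\R^3$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} showed that it is globally well posed and preserves higher Sobolev regularity. It governs the condensate of a Bose gas with three-body repulsion. This paper concerns the full many-body wave function of such a gas.

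On $L^2_s((\R^3)^N)$ we consider
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_e W_e,\qquad W=N^{-2}V_N,
\]
where $e$ runs over the triples of particles, $W_e=W(x_e)$, and
\[
V_N(x_1,x_2,x_3)=N^{6\beta}V\big(N^\beta(x_1-x_2),N^\beta(x_1-x_3)\big).
\]
We assume that $0\le V\in L^\infty(\R^6)$ has compact support and that $V_N$ is symmetric in its three arguments. On the length scale $\ell=N^{-\beta}$ the coupling constant is $\lambda=N^{4\beta-2}$. The critical value $\beta=1/2$ is the Gross--Pitaevskii regime.

At the level of reduced density matrices, the quintic NLS was derived by T. Chen and Pavlovi\'c \cite{CP} in lower dimensions, by X. Chen and Holmer \cite{CH} on $\mathbb T^3$ for $\beta<1/9$, and by Nam and Salzmann \cite{NS} for $\beta<1/6$. Triay and Visconti \cite{TV} recently reached $\beta=1/2$, with a fraction $O(N^{-1/2})$ of excited particles. In the stationary problem at $\beta=1/2$, Nam, Ricaud and Triay \cite{NRT} found the leading order of the energy and Brooks \cite{Brooks} the correction of order $N^{1/2}$.

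An approximation in $L^2((\R^3)^N)$ is much finer, since it detects a single misplaced particle. It was obtained by X. Chen \cite{Chen} for $\beta=0$ and by Nam and Salzmann \cite{NS} for $\beta<1/6$. To our knowledge this range has not been extended since. For pair interactions the whole range is understood: see \cite{LNS} for the mean-field regime, \cite{BCS,BNNS} for the subcritical scalings, and Caraci, Oldenburg and Schlein \cite{COS} for the Gross--Pitaevskii regime.

We prove the norm approximation for all $0<\beta\le1/2$. The method differs from that of the works on dynamics just cited. We use no a priori bound on the many-body solution, and construct an approximate solution whose error is small in $L^2$.

\section{Main results}

\subsection{Effective equations}
For a translation invariant function of $x_1,\dots,x_k\in\R^3$, let $\ip$ denote integration over $x_2,\dots,x_k$. Write $V_{ijk}=V(x_i-x_j,x_i-x_k)$. The zero-energy scattering solutions of three and four particles are the decreasing limits
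\[
f_\lambda=\lim_{s\to\infty}e^{-s(-\Delta+\lambda V_{123})}1,\qquad
f^{(4)}=\lim_{s\to\infty}e^{-s(-\Delta+\sum_{e\subset\{1,2,3,4\}}V_e)}1 .
\]
We set
\[
f_N(x)=f_\lambda(N^\beta x),\qquad v=V_Nf_N,\qquad c_V=\ip V_{123}\,(f^{(4)}-f_1)\le0 .
\]
The last integral converges by the proof of Lemma \ref{lem:hard}. The condensate solves
\begin{equation}\label{Hartree}
\begin{gathered}
i\partial_tu=(-\Delta+w)u,\qquad u(0)=u_0,\\
w(x)=\frac12\iint v(x,y,z)|u(y)|^2|u(z)|^2\,dy\,dz+\mathbf 1_{\beta=1/2}\,\frac{2c_V}{3\sqrt N}|u(x)|^6 .
\end{gathered}
\end{equation}
The replacement of $V_N$ by $V_Nf_N$ follows \cite{BCS,BNNS}. The septic term moves $u$ by $O(N^{-1/2})$, which is the scale seen by the $N$-body norm. It has the same order as the energy correction in \cite{Brooks}.

Let $\cF$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$, annihilation operators $a_x$ and number operator $\cN$. Let $Q=1-|u\rangle\langle u|$, and let $\cF_+(t)$ be the Fock space over $\{u(t)\}^\perp$. As in \cite{LNSS}, a vector $\Phi\in\cF_+(t)$ defines the $N$-body vector
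\[
U_N(t)^*\Phi=\sum_{n=0}^N\frac{a^*(u(t))^{N-n}}{\sqrt{(N-n)!}}\,\Phi^{(n)} .
\]
Put $k_v(x,y)=\int v(x,y,z)|u(z)|^2dz$. Let $K_1=Q\widetilde K_1Q$, where $\widetilde K_1$ has the kernel $k_v\,u\otimes\bar u$, and let $K_2=(Q\otimes Q)(k_v\,u\otimes u)$. The excitations solve the Bogoliubov equation
\begin{equation}\label{Bog}
\begin{gathered}
i\partial_t\Phi=\big(\dG(-\Delta+w)+\bK_v\big)\Phi,\qquad \Phi(0)=\Phi_0,\\
\bK_v=\dG(K_1)+\frac12\iint\big(K_2(x,y)a_x^*a_y^*+\text{h.c.}\big)\,dx\,dy .
\end{gathered}
\end{equation}
This equation defines a unitary propagator that maps $\cF_+(0)$ to $\cF_+(t)$ \cite[Theorems 7, 8]{LNS}.

\subsection{Norm approximation}
Fix $T>0$ and a normalized $u_0\in H^\infty=\bigcap_mH^m(\R^3)$. Let $\cD$ be the span of the vectors $a^*(\phi_1)\cdots a^*(\phi_n)\Omega$ with $n\ge0$ and $\phi_j\in H^\infty\cap\{u_0\}^\perp$. It is dense in $\cF_+(0)$.

\begin{theorem}[Subcritical scalings]\label{thm:sub}
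Let $0<\beta<1/2$. There are $\alpha=\alpha(\beta)>0$ and real phases $\theta_N(t)$ such that, for every $\Phi_0\in\cF_+(0)$,
\[
\lim_{N\to\infty}\sup_{0\le t\le T}\big\|e^{-itH_N}U_N(0)^*\Phi_0-e^{i\theta_N(t)}U_N(t)^*\Phi(t)\big\|=0 .
\]
The error is $O(N^{-\alpha})$ if $\Phi_0\in\cD$. If $\beta<3/8$, the same holds with $v=V_N$ in \eqref{Hartree} and \eqref{Bog}.
\end{theorem}

The choice $v=V_N$ gives the equations of \cite[Theorem 2]{NS}. For $\beta=1/2$ we need a Jastrow factor \cite{Jastrow}, as anticipated in \cite{NS}. With $d_e$ the diameter of the triple $x_e$, define
\[
\cJ_N=\prod_{e:\ d_e\le N^{-1/3}}f_N(x_e),\qquad
\Psi_N^{\rm app}(t)=\frac{\cJ_NU_N(t)^*\Phi(t)}{\|\cJ_NU_N(t)^*\Phi(t)\|}.
\]
Correlations are cut off on the same scale in \cite{TV}.

\begin{theorem}[Gross--Pitaevskii regime]\label{thm:GP}
Let $\beta=1/2$. There are $\alpha>0$ and real phases $\theta_N(t)$ such that, for every normalized $\Phi_0\in\cD$ and all large $N$,
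\[
\sup_{0\le t\le T}\big\|e^{-itH_N}\Psi^{\rm app}_N(0)-e^{i\theta_N(t)}\Psi_N^{\rm app}(t)\big\|\le CN^{-\alpha}.
\]
\end{theorem}

The modified potential and the Jastrow factor are both necessary.

\begin{theorem}[Optimality]\label{thm:opt}
Let $\int V>0$.

(i) Let $3/8<\beta<1/2$, and define $u^\circ,U_N^\circ,\Phi^\circ$ with $v=V_N$. For every sufficiently small $t>0$ and every $\Phi_0\in\cF_+(0)$,
\[
\big\langle U_N^\circ(t)^*\Phi^\circ(t),\,e^{-itH_N}U_N(0)^*\Phi_0\big\rangle\to0 .
\]

(ii) In Theorem \ref{thm:GP}, for every $t\in[0,T]$,
\[
\liminf_{N\to\infty}\inf_\theta\|\Psi^{\rm app}_N(t)-e^{i\theta}U_N(t)^*\Phi(t)\|>0 .
\]
\end{theorem}

Part (ii) contrasts with the pair-interaction case, where the cubic correlations can be removed from the final approximation \cite{COS}.

Our results have three limitations. We need more regularity than the assumption $u_0\in H^4$ of \cite{NS}. The exponent $\alpha$ is small, and we compute neither $\alpha$ nor the global phase. Finally, at $\beta=1/2$ the initial data must be correlated, as in \cite{COS}.

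\subsection{Ideas of the proofs}
We look for an approximate solution $e^GU_N^*\Phi'$. Here $\Phi'$ solves \eqref{Bog} with the interaction smoothed at a frequency $\Lambda=N^\varepsilon$, and $G=G_1+G_2+G_3$ is a sum of few-body functions.

The term $G_1$ treats distances up to a scale $R$ slightly below $N^{-1/3}$. On this scale the particles form clusters of bounded size. On each cluster, $e^{G_1}$ is the heat flow $e^{-R^2H}1$ of the cluster Hamiltonian. This solves the scattering problems of all relevant orders at once and leaves bounded effective potentials. The term $G_2$ removes the frequencies above $\Lambda$ from the effective three-body potential. A few errors of size about $1$ remain, and $G_3$ smooths them on a scale slightly above $N^{-1/3}$.

The errors are sums over particles, and we bound their fluctuations by conditional expectations in the spirit of Hoeffding \cite{Hoeffding}. An exponential estimate shows that multiplication by $e^G$ costs only a small power of $N$. Cluster expansions based on the Feynman--Kac formula go back to Ginibre \cite{Ginibre}. Products of a Jastrow factor and a Bogoliubov state were used as trial states for the energy in \cite{BCOPS}.

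\medskip\noindent\textbf{Organization of the paper.}
Sections \ref{sec:H} and \ref{sec:B} treat the effective equations, and Section \ref{sec:op} contains the operator bounds. We construct $G$ in Section \ref{sec:G}. Theorems \ref{thm:sub} and \ref{thm:GP} are proved in Section \ref{sec:main}, and Theorem \ref{thm:opt} in Section \ref{sec:opt}.

\medskip\noindent\textbf{Conventions.}
We first fix a small $\delta>0$, with $\delta<\beta-1/3$ if $\beta>1/3$. Next we fix $M=\lceil C_1/\delta\rceil$, where $C_1$ is a large absolute constant. Last we choose $\varepsilon>0$ small in terms of $\beta$ and $\delta$. Put
\[
R=N^{-1/3-\delta},\quad R'=N^{-1/3+\delta},\quad \bar R=N^{-1/3+3\delta},\quad \nu=NR^3=N^{-3\delta},\quad \Lambda=N^\varepsilon .
\]
All bounds are uniform in $t\in[0,T]$ and large $N$. We write $A\lesssim B$ for $A\le C(\log N)^CB$. The constant in $N^{O(\delta)}$ is absolute, and the exponent in $\Lambda^C$ is independent of $\varepsilon$. A quantity is \emph{small} if it is $O(N^{-c})$ with $c>0$ independent of $\varepsilon$. Thus $\Lambda^C$ times a small quantity is $O(\Lambda^{-1})$. Unless stated otherwise, $\Phi_0\in\cD$ is normalized, and $v$ is $V_Nf_N$ or, if $\beta<3/8$, possibly $V_N$.

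\section{Quintic Hartree equation}\label{sec:H}

\begin{lemma}[Uniform estimates]\label{lem:H}
For large $N$, equation \eqref{Hartree} has a unique smooth solution on $[0,T]$. The functions $u,\partial_tu,w,\partial_tw$ are bounded in every $H^m$, uniformly in $N$.
\end{lemma}

\begin{proof}
Let $\varphi$ solve \eqref{NLS} with $b=\lim_N\frac12\ip v$ and $\varphi(0)=u_0$. By \cite{CKSTT}, $\varphi\in C([0,T];H^m)$ for all $m$. The quintic term in \eqref{Hartree} is an average of products of translates of $u$ and $\bar u$. The weight $v$ has bounded mass and concentrates at the origin. So the nonlinearity is Lipschitz on bounded subsets of $H^2$, uniformly in $N$, and its value at $\varphi$ tends to $b|\varphi|^4\varphi$ in $H^2$. Gronwall's inequality and a continuity argument give existence on $[0,T]$ and $\|u-\varphi\|_{H^2}\to0$. The bound $\|wu\|_{H^m}\le C(\|u\|_\infty)\|u\|_{H^m}$ then propagates all higher norms.
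\end{proof}

\section{Bogoliubov equation}\label{sec:B}

Let $v'$ be a real, symmetric, translation invariant three-body kernel with $\ip|v'|\le C$. Assume that its Fourier transform in the relative variables satisfies
\begin{equation}\label{vprime}
\operatorname{supp}\hat v'\subset\{|p|\le C\Lambda\},\qquad |\hat v(p)-\hat v'(p)|\le C\Lambda^{-1}\langle p\rangle .
\end{equation}
The choice of $v'$ is made in Section \ref{sec:soft}. Let $\Phi'$ solve \eqref{Bog} with $\bK_{v'}$ in place of $\bK_v$ and with the same $u,w,\Phi_0$.

\begin{lemma}[Bogoliubov dynamics]\label{lem:B}
(a) There are $\kappa>0$ and real $\vartheta(t)$, with $\vartheta(0)=0$ and both independent of $\Phi_0$, such that
\[
\|e^{\kappa\cN}\Phi\|+\|e^{\kappa\cN}\Phi'\|\le C,\qquad\|\Phi-e^{i\vartheta}\Phi'\|\le C\Lambda^{-1/8}.
\]
(b) For all $m,q$ we have $\|(\cN+1)^ma_{x_1}\cdots a_{x_q}\Phi'\|_{H^m(\R^{3q};\cF)}\le C\Lambda^C$.

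(c) Let $\mathsf k$ be a Hilbert--Schmidt operator and $D\in\{1,\partial_1,\partial_2,\partial_3\}$. For a number $c$ independent of $\Phi_0$,
\[
\|\dG(\mathsf kD)\Phi'\|+\Big\|\Big(\iint\mathsf k(x,y)(Da_x)a_y-c\Big)\Phi'\Big\|\le C\Lambda^{1/2}\|\mathsf k\|_{\rm op}.
\]
\end{lemma}

\begin{proof}
Primes refer to $v'$. The Fourier transform of $k_v\,u\otimes u$ is a multiple of
\[
\iint\hat v(p_1,p_2)\,\hat u(p-p_1)\,\hat u(q-p_2)\,\widehat{|u|^2}(p_1+p_2)\,dp_1dp_2 .
\]
By Lemma \ref{lem:H} it is bounded by $\mu(p)\phi(p+q)$, where $\phi$ is bounded in $L^1\cap L^2$ with any polynomial weight. Here $\mu=1$ for $v$, $\mu=\langle p/\Lambda\rangle^{-n}$ with arbitrary $n$ for $v'$, and $\mu=\min\{1,\langle p\rangle/\Lambda\}$ for $v-v'$. Analogous bounds hold for $\widetilde K_1$ and for time derivatives. The projections $Q$ add only smooth terms of finite rank.

Put $B=w+K_1$ and $L=(1-\Delta_x-\Delta_y)^{-1}K_2$. It follows that $B$ and $K_2$ are bounded on every $H^r$, and that $B-B'$ and $K_2-K_2'$ are $O(\Lambda^{-1/4})$ from $H^{r+1/4}$ to $H^r$. Moreover, as kernels on $\R^6$,
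\[
\|L\|_{H^{1/4}}+\|L'\|_{H^{1/4}}\le C,\quad \|L-L'\|_2\le C\Lambda^{-1/2},\quad \|L'\|_{H^m}\le C\Lambda^{m-1/2}\ \ (m\ge1),
\]
and likewise for $\partial_tL$ and $\partial_tL'$.

The propagator $\cU$ of \eqref{Bog} satisfies $\cU^*a\,\cU=\sU a+\sV a^*$, where
\[
i\partial_t\sU=(-\Delta+B)\sU+K_2\overline\sV,\qquad i\partial_t\sV=(-\Delta+B)\sV+K_2\overline\sU,
\]
with $\sU(0)=1$ and $\sV(0)=0$. By Duhamel's formula, $\sU$ and $\sV$ are bounded on $H^r$, and $\sU-\sU'$ and $\sV-\sV'$ are $O(\Lambda^{-1/4})$ from $H^{r+1/4}$ to $H^r$. To get Hilbert--Schmidt bounds we integrate by parts in time, as in \cite{GM}. The operator $\mathsf Z=\sV+L\overline\sU$ solves
\[
i\partial_t\mathsf Z=(-\Delta+B)\mathsf Z+(L+i\partial_tL-BL-L\overline B)\overline\sU-L\overline{K_2}\sV .
\]
Every source term contains $L$ or $\partial_tL$. Gronwall's inequality gives
\[
\|\langle\nabla\rangle^{1/4}\sV\|_{\rm HS}+\|\langle\nabla\rangle^{1/4}\sV'\|_{\rm HS}\le C,\qquad
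\|\langle\nabla\rangle^m\sV'\|_{\rm HS}\le C\Lambda^{m-1/2}.
\]
In the equation for $\mathsf Z-\mathsf Z'$, each loss of $1/4$ derivative is absorbed by $\mathsf Z$, $L$ or $\partial_tL$. Hence $\|\sV-\sV'\|_{\rm HS}\le C\Lambda^{-1/4}$.

We now use standard identities for Bogoliubov transformations. We have $\sU^*\sV=\sV^T\overline\sU$ and $\|\sU^{-1}\|\le1$. The vector $\Omega_t=\cU\Omega$ satisfies
\[
a_x\Omega_t=a^*(\tau(x,\cdot))\Omega_t,\qquad
\|e^{\kappa\cN}\Omega_t\|^2=\det\big(1-(e^{4\kappa}-1)\sV\sV^*\big)^{-1/2},
\]
where $\tau=\sV\overline\sU^{-1}$ is symmetric. Also $\cU a^*(\phi)\cU^*=a^*(\sU\phi)-a(\sV\bar\phi)$. This gives the exponential bounds in (a). The expectation of $\cN$ in $\cU'^*\cU\Omega$ equals
\[
\|(\sU'-\sU)^*\sV+(\sV-\sV')^T\overline\sU\|_{\rm HS}^2\le C\Lambda^{-1/2},
\]
so $\|\Omega_t-e^{i\vartheta}\Omega_t'\|\le C\Lambda^{-1/4}$ for some $\vartheta$. By interpolation the bound $C\Lambda^{-1/8}$ holds with any power of $\cN$ inserted. Applying the evolved creation operators proves (a).

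The same identities show that $\Phi'$ is a sum of boundedly many vectors $a^*(\psi_1)\cdots a^*(\psi_n)\Omega_t'$, with
\[
\|\psi_j\|_{H^m}+\|\tau'\|_{H^m}\le C(1+\Lambda^{m-1/2})\qquad(m=0,1,2,\dots).
\]
Commuting the annihilation operators to the right proves (b). In (c) we take $c=\iint\mathsf k\,D_x\tau'$. Every other term applies $\mathsf k$ as an operator to $D\tau'$ or $D\psi_j$, which gives the claim.
\end{proof}

\section{Operator bounds on Fock space}\label{sec:op}

Put $\Xi=U_N(t)^*\Phi'(t)$, $a_0=a(u)$ and $b_x=a_x-u(x)a_0$. On $N$-body vectors, $\cN$ denotes the number of excitations $\int b_x^*b_x$.

\subsection{Norms of kernels}
For a function $h$ of $k$ points, let $X_h$ be $1/k!$ times the sum of $h$ over all ordered $k$-tuples of distinct particles. For $J\subset\{1,\dots,k\}$ put
\[
h_J=\int h\prod_{i\notin J}|u(x_i)|^2dx_i .
\]
The mean of $X_h$ in $u^{\otimes N}$ is $\E X_h=\binom Nkh_\emptyset$. Define
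\begin{gather*}
\fn_J(h)=N^{k-|J|/2}\max_{i\in J}\sup_{x_i}\|h_J\|_{L^2(dx_{J\setminus i})},\qquad \fn(h)=\sum_{J\ne\emptyset}\fn_J(h),\\
\fn'(h)=\sum_{\emptyset\ne B\subset J}N^{k-(|J|+|B|)/2}\sup_{x_B}\|h_J\|_{L^2(dx_{J\setminus B})}.
\end{gather*}
For translation invariant $\mu$, define $\fm_J(\mu)$ and $\fm(\mu)$ like $\fn_J(|\mu|)$ and $\fn(|\mu|)$, with $|u|^2$ replaced by $1$. Then $|h|\le|\mu|$ implies $\fn_J(h)\le C\fm_J(\mu)$. A numerical index $j$ denotes the maximum over $|J|=j$. In particular
\[
\fm_1(\mu)=N^{k-1/2}\ip|\mu|,\qquad \tn\mu:=\fm_k(\mu)=\Big(N^k\ip|\mu|^2\Big)^{1/2}.
\]

Let $d$ be the diameter of the configuration. A kernel is \emph{$\rho$-local} if it is $O(N^{-n}\langle d\rangle^{-n})$ on $\{d\ge\rho\}$ for every $n$. Such tails contribute $O(N^{-\infty})$ to all our norms, and we omit them. For $\rho$-local $\mu$,
\begin{equation}\label{local}
\fm(\mu)\le C(1+N\rho^3)^k\tn\mu,\qquad \fn'(\mu)\le C(1+N\rho^3)^k\|\mu\|_\infty .
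\end{equation}
The first bound is the Cauchy--Schwarz inequality: an integrated variable confined to a ball of radius $\rho$ costs $(N\rho^3)^{1/2}$. Since $N(R\log^2N)^3\le1$, variables confined on the scale $R\log^2N$ cost nothing.

Next, let $\mu$ be a $\rho$-local kernel of the variables $x_S$, with $1\in S$. Attach new variables by putting $\mu^T=\mu\prod_{j\in T}\mathbf 1(|x_j-x_1|\le C\rho)$. Direct integration gives
\begin{equation}\label{attach}
\fm_J(\mu^T)\le C
\begin{cases}
\fm_{J\cap S}(\mu)\,(N\rho^3)^{|T|-|J\cap T|/2},&J\cap S\ne\emptyset,\\
\fm_1(\mu)\,(N\rho^3)^{|T|-(|J|-1)/2},&J\subset T.
\end{cases}
\end{equation}
Finally, the three-body kernel $\omega=N^{-2}(\ell+d)^{-4}\le1$ satisfies
\begin{equation}\label{omega}
\fm_1(\omega\mathbf 1_{d\le\rho})\le CN^{1/2}\rho^2,\qquad \fm_2(\omega\mathbf 1_{d\le\rho})\le C\rho^{1/2},\qquad \tn\omega\le CN^{\beta-1/2}.
\end{equation}

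\subsection{Fluctuation estimates}
From now on, the number $c$ in an expression $c\,\Xi$ may depend on $N$ and continuously on $t$, but not on $\Phi_0$.

\begin{lemma}[Multiplication operators]\label{lem:W}
Let $h$ be a $k$-body kernel with $k\le3M$.

(a) $\|(X_h-\E X_h)\Xi\|\le C\fn(h)$.

(b) $\|(X_h-\E X_h)^p\,\Xi\|\le C_p(\fn(h)+\fn'(h))^p$ for every integer $p\ge1$.

(c) If $h$ is symmetric and $w_h=N^{k-1}h_{\{1\}}/(k-1)!$, then
\[
\|(X_h-X_{w_h}-c)\Xi\|\le CN^{-1}\fn_1(h)+C\sum_{j\ge2}\fn_j(h).
\]
For $h=N^{-2}v'$ we have $\|(X_h-X_{w_h}-c)\Xi-U_N^*\bK_{v'}\Phi'\|\le C\Lambda^CN^{-1/2}$.
\end{lemma}

\begin{proof}
Insert $a_x=u(x)a_0+b_x$ into $X_h=\frac1{k!}\int h\,a^*_{x_1}\cdots a^*_{x_k}a_{x_1}\cdots a_{x_k}$. A term is labelled by the sets $I$ and $I'$ of variables carrying $b$ and $b^*$. Put $J=I\cup I'$ and $B=I\cap I'$. The variables outside $J$ produce $h_J$. The operators $a_0,a_0^*$ produce $N^{k-(|J|+|B|)/2}(1+O((\cN+1)/N))$. We use the standard bound
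\begin{equation}\label{create}
\Big\|\int b^*_{x_1}\cdots b^*_{x_p}\psi(x)\,dx\Big\|\le C\|(\cN+1)^{p/2}\psi\|_{L^2(dx)}
\end{equation}
and the Cauchy--Schwarz inequality in $x_{I\setminus B}$. Applied to any vector $\Psi$, a term with $J\ne\emptyset$ then has norm at most
\[
CN^{k-(|J|+|B|)/2}\sup_{x_B}\|h_J\,u^{\otimes(J\setminus B)}\|_2\,\|(\cN+1)^k\Psi\|.
\]
The term $J=\emptyset$ equals $\E X_h+O(N^{-1/2}\fn_1(h)\cN)$. Each term changes $\cN$ by at most $k$, so iteration and Lemma \ref{lem:B}(a) give (b).

For (a) it remains to improve the terms with $B\ne\emptyset$. Pick $i\in B$. Lemma \ref{lem:B}(b) and Sobolev's inequality give
\[
\Big\|(\cN+1)^k\prod_{j\in I}b_{x_j}\Xi\Big\|\le C\Lambda^C\Theta(x_i),\qquad \|\Theta\|_2\le1 .
\]
Such a term is therefore at most $C\Lambda^CN^{-1/2}\fn_J(h)$.

For (c), expand the powers of $a_0,a_0^*$ in $\cN/N$. The terms with $|J|\le1$ agree with
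\[
X_{w_h}=\langle u,w_hu\rangle(N-\cN)+\int w_h\,(u\,b_x^*a_0+\bar u\,a_0^*b_x+b_x^*b_x)
\]
up to a constant and an error $O(N^{-1}\fn_1(h))$. For $h=N^{-2}v'$, the terms with $|J|=2$ and $B=\emptyset$ give $\bK_{v'}$, up to relative errors $(\cN+1)/N$. The rest is $O(\Lambda^CN^{-1/2})$, since $\fn_2(h)\le C\Lambda^C$ and $\fn_3(h)\le C\Lambda^CN^{-1/2}$ by \eqref{vprime}.
\end{proof}

For a smooth, possibly vector valued function $\psi$ of $k$ points, let $[\psi](z)$ be the supremum of its derivatives of order at most $3$ over $\{|x_1-z|\le1\}$. If $g$ is translation invariant and $\psi$ is symmetric, then
\begin{equation}\label{swap}
\Big|\sum_i\nabla_ig\cdot\nabla_i\psi\Big|=\Big|\sum_i\nabla_ig\cdot(\nabla_i-\nabla_1)\psi\Big|\le Cd\,|\nabla g|\,[\psi](x_1).
\end{equation}
Indeed, $\nabla_1\psi$ equals $\nabla_i\psi$ evaluated with $x_1$ and $x_i$ exchanged.

\begin{lemma}[First order operators]\label{lem:D}
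Let $A$ be a permutation symmetric $k$-body operator of order at most one, and let $X_A$ be its sum over all $k$-element sets of particles. Assume that $|A\psi|\le\mu\,[\psi](x_1)$ for symmetric $\psi$, with $\mu$ translation invariant. Let $T_{pq}$ be the part of $X_A\Xi$ with $p$ operators $b^*$ and $q$ operators $b$. Then
\[
T_{00}=c\,\Xi+O(N^{-1/2}\fm_1(\mu)),\qquad |c|\le CN^{1/2}\fm_1(\mu),
\]
\[
\|T_{pq}\|\le C\Lambda^CN^{-q/2}\fm_p(\mu)\quad(p\ge1),\qquad \|T_{0q}\|\le C\Lambda^CN^{(1-q)/2}\fm_1(\mu).
\]
For $q=0$ the factor $\Lambda^C$ is absent, and it suffices that $|Au^{\otimes k}|\le\mu\,\Theta(x_1)$ with $\|\Theta\|_2\le C$.
\end{lemma}

\begin{proof}
Let $\psi_q(x)$ be the part of $a_{x_1}\cdots a_{x_k}\Xi$ with $q$ operators $b$. It is symmetric in $x$. By Lemma \ref{lem:B}(b) and Sobolev's inequality,
\[
\big\|[(\cN+1)^k\psi_q]\big\|_2\le C\Lambda^CN^{(k-q)/2},
\]
and $\psi_0=u^{\otimes k}a_0^k\Xi$. By symmetry we may let the operators $b^*$ carry $x_1,\dots,x_p$. The other creation operators give $N^{(k-p)/2}$ and an integration against $\bar u$. For $p\ge1$ apply \eqref{create}. For $p=0$ use $u(x_1)\in L^2$.
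\end{proof}

\subsection{Exponential estimate}
Tile $\R^3$ with cubes $\square$ of side $N^{-1/3}$, and let $\square^*$ be the concentric cube of triple side. Let $\E^{\rm P}$ be the expectation for the Poisson process of intensity $N|u|^2$.

\begin{lemma}[Exponential bound]\label{lem:exp}
Let $Z=\sum_\square Z_\square$ be a function of finite particle configurations. Assume that $Z_\square$ depends only on the particles in $\square^*$ and that $-C\sum_{e\subset\square^*}\omega_e\le Z_\square\le0$. Then for all $q\ge1$, $\kappa>0$ and $\psi\in\cF_+(t)$,
\[
\|e^{q(Z-\E^{\rm P}Z)}U_N^*\psi\|\le C_{q,\kappa}N^{1/4}\|e^{\kappa\cN}\psi\| .
\]
\end{lemma}

\begin{proof}
Sort the pairs of triples in $\square^*$ by their overlap. Then \eqref{omega} gives
\[
|\E^{\rm P}Z_\square|\le CN^{1/3}\int_{\square^*}|u|^2,\qquad \E^{\rm P}Z_\square^2\le C\int_{\square^*}|u|^2 .
\]
In particular $Z-\E^{\rm P}Z\le CN^{1/3}$, which handles the sectors $\cN>\sqrt N$ of $\psi$.

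For the other sectors we pass to coherent states, as in \cite{RS}. Let $\mathcal W$ be the Weyl operator of $\sqrt Nu$. Then $U_N^*\psi$ is the $N$-particle component of $\mathcal W\tilde\psi$, where
\[
\tilde\psi^{(n)}=\Big(\frac{e^{-N}N^{N-n}}{(N-n)!}\Big)^{-1/2}\psi^{(n)} .
\]
For $n\le\sqrt N$ this coefficient is at most $CN^{1/4}$. Since $Z$ conserves the particle number, it suffices to show that
\[
\mathcal W^*e^{2q(Z-\E^{\rm P}Z)}\mathcal W\le Ce^{2\kappa\cN}\quad\text{on }\cF .
\]
Colour the cubes with $27$ colours so that the enlarged cubes of one colour are disjoint. By H\"older's inequality we may keep only one colour and replace $2q$ by $r=54q$.

The operator $A=\mathcal W^*e^{rZ_\square}\mathcal W$ acts on the Fock space over $L^2(\square^*)$ and satisfies $0\le A\le1$. Its vacuum expectation is at most $1+r\E^{\rm P}Z_\square+r^2\E^{\rm P}Z_\square^2$. Its vacuum variance is at most $r^2\E^{\rm P}Z_\square^2$. Let $P_0$ be the vacuum projection. The Cauchy--Schwarz inequality for the off-diagonal part of $A$ gives
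\[
A\le m_\square P_0+(1+\kappa)(1-P_0)\le m_\square e^{2\kappa\cN},
\]
where $m_\square=\exp(r\E^{\rm P}Z_\square+C\E^{\rm P}Z_\square^2)$. In the second step we used $m_\square\ge e^{-\kappa}$ for large $N$. Take the tensor product over the cubes and use $\sum_\square\E^{\rm P}Z_\square^2\le C$.
\end{proof}

\section{Transformation of the many-body dynamics}\label{sec:G}

If $\beta\le1/3$, we set $G_1=G_3=0$ and $E_3=W$. Sections \ref{sec:hard} and \ref{sec:corr} are needed only for $\beta>1/3$, in which case $\ell\le R$.

\subsection{Short distances}\label{sec:hard}
For a set $S$ of at most $M$ particles, put $\cV_S=\sum_{e\subset S}W_e$ and $H_S=-\Delta+\cV_S$. Define
\[
F_S=e^{-sH_S}1,\qquad g_S=\sum_{B\subset S}(-1)^{|S\setminus B|}\log F_B,\qquad E_S=-\partial_sg_S,
\]
all evaluated at $s=R^2$. Then $\log F_S=\sum_{B\subset S}g_B$, and $g_S=0$ for $|S|\le2$. We write $g_k,E_k$ for the kernels with $|S|=k$, and set
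\[
G_1=\sum_{k=3}^MX_{g_k}.
\]
The heat equation reads $\cV_S-\Delta\log F_S-|\nabla\log F_S|^2=\sum_{B\subset S}E_B$. M\"obius inversion gives
\begin{equation}\label{moebius}
\mathbf 1_{|S|=3}W_S-\Delta g_S-\sum_{A\cup B=S}\nabla g_A\cdot\nabla g_B=E_S .
\end{equation}

\begin{lemma}[Cluster functions]\label{lem:hard}
We have $-C\sum_{e\subset S}\omega_e\le\log F_S\le0$. The kernels $g_k,\nabla g_k,\Delta g_k,E_k$ are $R\log^2N$-local. For $k\ge3$,
\begin{equation}\label{g-all}
|E_k|\le C\nu^{-2},\qquad |\nabla g_k|^2+|\Delta g_k|\lesssim N,\qquad N\int|\nabla g_k|^2dx_i\lesssim N^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{g-3}
|g_3|\le C\omega,\qquad(\ell+d)|\nabla g_3|\lesssim\omega,\qquad 0\le E_3\le CN^{-2}R^{-6}e^{-cd^2/R^2},
\end{equation}
and for $k\ge4$,
\begin{equation}\label{g-4}
\tn{g_k}+R\tn{\nabla g_k}\lesssim N^{-1/12},\qquad\tn{E_k}\lesssim\nu^{(k-7)/2},\qquad\fm_1(E_k)\lesssim\nu^{k-4}.
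\end{equation}
Finally, the following two quantities are small:
\begin{equation}\label{masses}
N^{1/2}\Big(N^2\ip E_3-\ip v\Big),\qquad N^{7/2}\ip E_4-4c_V\mathbf 1_{\beta=1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Pointwise bounds.} By the Feynman--Kac formula, $F_S$ is the expectation of $\exp(-\int_0^s\cV_S)$ along Brownian motion, and $|e^{-tH_S}\psi|\le e^{t\Delta}|\psi|$. Also $-\partial_sF_S=e^{-sH_S}\cV_S$. The relative coordinates of a triple range over $\R^6$, so
\begin{equation}\label{heat}
e^{t\Delta}W\le CN^{-2}(\ell^2+t)^{-3}e^{-cd^2/(\ell^2+t)},\qquad\int_0^\infty e^{t\Delta}W\,dt\le C\omega .
\end{equation}
Jensen's inequality gives the bound on $\log F_S$, and in particular $F_S\ge c$. The pointwise bounds on $E_k$ and $E_3$ follow.

For $i\in B\subset S$ put $D=F_{B\setminus i}-F_B$ and $\omega^{(i)}=\sum_{i\in e\subset S}\omega_e$. By \eqref{heat}, $0\le D\le C\omega^{(i)}$ at all times. Let $r=c\min\{R,\ell+\min_ed_e\}$. On a parabolic cylinder of radius $r$, each $\omega_e$ varies by a bounded factor, and $W_e\le Cr^{-2}\omega_e$. Hence $|(\partial_t-\Delta)D|\le Cr^{-2}\omega^{(i)}$ there. The interior gradient estimate gives $|\nabla D|\le C\omega^{(i)}/r$, and likewise $|\nabla F_B|\le C/r$. Pairing $B$ with $B\setminus i$ in the definition of $g_S$, we obtain
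\begin{equation}\label{leaf}
|g_S|+r|\nabla g_S|\le C\omega^{(i)}\qquad\text{for every }i\in S .
\end{equation}

\textbf{Locality.} Suppose that $S$ splits into groups $S_1,S_2$ at distance $\rho\ge R\log N$. The groups can interact only if some Brownian path moves by $c\rho$. So $F_B-F_{B\cap S_1}F_{B\cap S_2}$ and its $s$-derivative are $O(N^Ce^{-c\rho^2/R^2})$. The interior estimate gives the same for the gradient. The factorized terms cancel in the alternating sum. Thus $g_S,\nabla g_S,E_S$, and by \eqref{moebius} also $\Delta g_S$, obey this bound. If $d\ge R\log^2N$, such a splitting exists with $\rho\ge d/M$. This proves locality.

\textbf{Norms of $g_k$.} The remaining bounds in \eqref{g-all} and \eqref{g-3} follow from \eqref{leaf} and \eqref{moebius}, using $N\ell^{-2}\int\omega^2dx_i\le CN^{-3}\ell^{-7}\le CN^{1/2}$. For $k\ge4$, take the triple $e$ of least diameter and $i\notin e$. Then, for some $e'\ne e$,
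\[
|g_S|+(\ell+d_e)|\nabla g_S|\lesssim N^{-2}(\ell+d_e+d_{e'})^{-4}.
\]
We square and integrate over $d\le R\log^2N$. The contribution to $\tn{\nabla g_k}^2$ is $\lesssim\ell^{-1}$ if $|e\cap e'|=2$ and $\lesssim NR^2$ otherwise. The contribution to $\tn{g_k}^2$ is $\lesssim R$. This gives the first bound in \eqref{g-4}.

\textbf{Norms of $E_k$.} For $e\subset B$, Duhamel's formula gives
\[
0\le e^{-sH_e}W_e-e^{-sH_B}W_e\le\sum_{e'\ne e}\int_0^se^{(s-t)\Delta}W_{e'}e^{t\Delta}W_e\,dt .
\]
The times $t\ge s/2$ contribute at most $C\nu^{-2}\omega_{e'}$. For $t\le s/2$ we use the $L^1\to L^\infty$ bound for $e^{(s-t)\Delta}$ in the relative coordinates. The integrand is at most $CR^{-9}N^{-4}(\ell^2+t)^{-3/2}$ if $|e\cap e'|=2$, and at most $C\nu^{-4}$ otherwise. For $|S|\ge4$, $E_S$ is the alternating sum of the functions $F_B^{-1}e^{-sH_B}\cV_B-\sum_{e\subset B}E_e$. Since $|F_B^{-1}-1|\le C\sum_e\omega_e$, we get
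\[
|E_S|\le C\nu^{-2}\sum_{e\subset S}\omega_e+C\nu^{-3}N^{-1/2}.
\]
With locality and \eqref{omega}, this completes the proof of \eqref{g-4}.

\textbf{Integrals.} By \eqref{heat}, each $F_S$ is within $CN^{-2}R^{-4}$ of its limit as $s\to\infty$. We have $|E_3-e^{-sH_e}W|\le C\nu^{-2}\omega$ and $\ip e^{-sH_e}W=\ip WF_e$. Therefore
\[
N^2\ip E_3=\ip V_Nf_N+O(N^{-2/3+O(\delta)}).
\]
This treats the first quantity in \eqref{masses}. For the choice $v=V_N$ we use in addition that $\ip V_N(1-f_N)\le C\lambda$ and $\beta<3/8$.

For $|S|=4$, the function $\phi=F_S-1-\sum_e(F_e-1)$ and its derivatives are local, and
\[
\partial_s\phi=\Delta\phi-\sum_eW_e(F_S-F_e),\qquad|E_4+\partial_s\phi|\le C\nu^{-2}\sum_e\omega_e .
\]
Hence
\[
N^3\ip E_4=4N^3\ip W_{123}(F_S-F_{123})+O(N^{-2/3+O(\delta)}).
\]
On the support of $W_{123}$ we have $0\le F_{123}-F_S\le CN^{-2}(\ell+|x_4-x_1|)^{-4}$ at all times. So the main term is $O(N^{\beta-1})$, which suffices if $\beta<1/2$. If $\beta=1/2$, replacing $F_S$ and $F_{123}$ by their limits costs
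\[
CN^{-1}\int_{\R^3}\min\{R^{-4},|y|^{-4}\}\,dy\le CN^{-2/3+\delta}.
\]
After rescaling, the limit is $4c_VN^{-1/2}$.
\end{proof}

\subsection{Intermediate distances}\label{sec:soft}
Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $P_\rho=\zeta(-\rho^2\Delta)$ and
\[
v'=N^2P_{1/\Lambda}E_3,\qquad\gamma=\Delta^{-1}(1-P_{1/\Lambda})E_3,\qquad G_2=X_\gamma .
\]
Then $E_3-\Delta\gamma=N^{-2}v'$. Condition \eqref{vprime} follows from \eqref{g-3} and \eqref{masses}. For $\beta\le1/3$ it follows from $\ip|V_N-v|\le C\lambda$.

In the relative coordinates, the kernel of $\Delta^{-1}(1-P_\rho)$ has $m$-th derivatives $O(|x|^{-4-m}\langle x/\rho\rangle^{-n})$ for all $n$. Consequently, for all $\beta$,
\begin{equation}\label{gamma}
|\gamma|+(R+d)|\nabla\gamma|\le CN^{-2}(R+d)^{-4}\langle\Lambda d\rangle^{-n}.
\end{equation}
For $\beta>1/3$ we split $\gamma=\gamma^{\rm n}+\gamma^{\rm f}$, with $\gamma^{\rm n}=\Delta^{-1}(1-P_{R'})E_3$. The kernel $\nabla\gamma^{\rm n}$ is $R'N^\delta$-local, and
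\begin{equation}\label{nearfar}
\begin{gathered}
|\nabla\gamma^{\rm n}(x)-\nabla\gamma^{\rm n}(x')|\lesssim\nu^{-2}(|x-x'|+\ell),\\
|\nabla^2\gamma^{\rm f}|\le CN^{-2}(R'+d)^{-6}\langle\Lambda d\rangle^{-n}.
\end{gathered}
\end{equation}
The kernels $\gamma$, $\gamma^{\rm f}$, $E_3-N^{-2}v'$ and their derivatives have no frequencies below $\Lambda$. If $h$ is one of them, taking Fourier transforms gives
\begin{equation}\label{vanish}
\sup_{x_1}\Big|\iint h(x_1,x_2,x_3)\phi_2(x_2)\phi_3(x_3)\,dx_2dx_3\Big|=O(N^{-\infty})
\end{equation}
for $\phi_2,\phi_3$ bounded in every $H^m$.

The right side of \eqref{gamma} has
\begin{equation}\label{gamma-m}
\fm_1\le CN^{1/2},\qquad \fm_2\le C\Lambda^{-1/2},\qquad \fm_3\le CN^{-1/2}R^{-1}.
\end{equation}
We use \eqref{vanish} for $|J|=1$, and $|\gamma_{\{1,2\}}|\le CN^{-2}(R+|x_1-x_2|)^{-1}\langle\Lambda(x_1-x_2)\rangle^{-n}$ for $|J|=2$. This gives
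\begin{equation}\label{gamma-n}
\fn(\gamma)+\fn'(\gamma)\le C\Lambda^{-1/2}.
\end{equation}

For operators we write $\mathcal A\simeq\mathcal B$ if $\|(\mathcal A-\mathcal B-c)\Xi\|\le C\Lambda^{-1/2}$ for some $c$ independent of $\Phi_0$.

\begin{lemma}\label{lem:soft}
We have $|\nabla G_2|^2\simeq0$ and $\nabla G_2\cdot\nabla\simeq0$.
\end{lemma}

\begin{proof}
By \eqref{gamma}, $|\nabla\gamma|\le C\sum_\rho\mu_\rho$, where $\rho\ge R$ is dyadic and
\[
\mu_\rho=N^{-2}\rho^{-5}\langle\Lambda\rho\rangle^{-n}\mathbf 1_{d\le\rho},\qquad\fm_j(\mu_\rho)\le CN^{1/2}\rho\,(N\rho^3)^{-(j-1)/2}.
\]
The function $|\nabla G_2|^2$ is a sum of terms $\nabla\gamma_e\cdot\nabla\gamma_{e'}$. Apply \eqref{attach} to $\mu_\rho(x_e)\mu_{\rho'}(x_{e'})$, with $\rho\le\rho'$ and $T=e'\setminus e$. If $|T|\le1$, every $\fm_J$ is at most $N^{-1/2+O(\delta)}/\rho'$, and the sum is small.

Let $|T|=2$. By \eqref{vanish}, only the sets $J$ that meet both $e\setminus e'$ and $T$ matter. For these,
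\[
\fm_J\le C\rho\,\rho'^{-1/2}\langle\Lambda\rho'\rangle^{-n}\max\{1,(N\rho^3)^{-2}\}.
\]
The sum over $\rho\le\rho'$ is $O(\Lambda^{-1/2})$. Lemma \ref{lem:W}(a) proves the first claim.

For the second claim use Lemma \ref{lem:D} with $\mu=Cd|\nabla\gamma|$, as allowed by \eqref{swap}. By \eqref{gamma-m}, the terms with $p+q\ge3$ are $O(\Lambda^{-1})$, and $\|T_{20}\|\le C\Lambda^{-1/2}$. Terms in which at most one variable carries $b$ or $b^*$ are negligible by \eqref{vanish}. This leaves $T_{02}$ and the part of $T_{11}$ with $b,b^*$ in different variables. Up to errors $O(\Lambda^C/N)$, they have the form in Lemma \ref{lem:B}(c), with kernels bounded, apart from projections $Q$, by
\[
CN^2\int|\nabla\gamma(x,y,z)|\,dz\le C|x-y|^{-2}\langle\Lambda(x-y)\rangle^{-n}.
\]
Schur's test gives $\|\mathsf k\|_{\rm op}\le C\Lambda^{-1}$, and the claim follows.
\end{proof}

\subsection{The corrector}\label{sec:corr}
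Let $\bar x$ be the centre of mass. We call a kernel $m(t,\bar x)h(x)$ \emph{admissible} if it has these properties:
\begin{itemize}
\item $h$ is a real, symmetric, translation invariant, $2R'N^\delta$-local function of $k\le7$ points;
\item $\|h\|_\infty+\tn h\le N^{O(\delta)}$;
\item $m,\partial_tm,\nabla m,\Delta m$ are bounded by $N^{O(\delta)}$;
\item $\|m\|_\infty\fm_1(h)$ is small, or else $m=1$ and $h=E_4$.
\end{itemize}
By Lemma \ref{lem:hard}, $E_4,\dots,E_7$ are admissible.

\begin{lemma}\label{lem:cross}
Each of $\nabla G_1\cdot\nabla G_2$ and $\nabla G_1\cdot\nabla$ is $\simeq$ to a sum of boundedly many $X_{mh}$, with admissible kernels of at most five points and small $\|m\|_\infty\fm_1(h)$.
\end{lemma}

\begin{proof}
\textbf{The term $\nabla G_1\cdot\nabla G_2$.} Group the products $\nabla g_S\cdot\nabla\gamma_e$ according to $S$ and $T=e\setminus S$. For fixed $S$ and $T$, the sum of the $\gamma_e$ is symmetric in $x_S$. So the exchange argument in \eqref{swap} applies, with \eqref{nearfar}. Put $\mu=(\ell+d_S)|\nabla g_S|$. By \eqref{omega}, \eqref{g-3} and \eqref{g-4}, $\fm(\mu)\lesssim1$ and $\fm_1(\mu)$ is small.

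The kernel coming from $\gamma^{\rm n}$ is $\lesssim\nu^{-2}\mu$ and $2R'N^\delta$-local. For $|S|\ge4$ its norm $\fm$ is at most $N^{-1/12+O(\delta)}$. For $|S|=3$ its symmetrization is admissible, with $m=1$ and $\fm_1\le N^{-1/6+O(\delta)}$.

The kernel coming from $\gamma^{\rm f}$ is bounded by a sum, over dyadic $\rho\ge R'$, of $C(N\rho^3)^{-2}\langle\Lambda\rho\rangle^{-n}\mu^T$. We use \eqref{attach}. If $J\subset T$, then $\fm_J\lesssim\fm_1(\mu)$. If $J$ meets $S$, then $\fm_J\lesssim(NR'^3)^{-1/2}$, except when $|T|=2$ and $J\subset S$. In that case $\fn_J=O(N^{-\infty})$ by \eqref{vanish}. So $\fn$ is small, and Lemma \ref{lem:W}(a) applies.

\textbf{The term $\nabla G_1\cdot\nabla$.} The contributions of $g_k$ with $k\ge4$ are $\simeq0$, by \eqref{swap}, \eqref{g-4} and Lemma \ref{lem:D}. For $k=3$ put $\Sigma=u\nabla^2u-\nabla u\otimes\nabla u$. Taylor's formula gives
\[
\nabla_iu^{\otimes3}=(u^2\nabla u)(\bar x)+(u\Sigma)(\bar x)(x_i-\bar x)+O(d^2\Theta(x_1)),\qquad\|\Theta\|_2\le C .
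\]
The first term drops out because $\sum_i\nabla_ig_3=0$. With $\eta=N^{-\delta}$, define
\[
m=\frac{\bar u^2\Sigma}{|u|^4+\eta^4},\qquad h^\sharp=\sum_i\nabla_ig_3\cdot m(\bar x)(x_i-\bar x).
\]
Then $h^\sharp$ is a sum of nine admissible kernels, and $|mu^3-u\Sigma|\le\eta|\Sigma|$. Hence the operator $A=\sum_i\nabla_ig_3\cdot\nabla_i-h^\sharp$ satisfies, on $d\le R\log^2N$,
\[
|Au^{\otimes3}|\lesssim(\eta+\eta^{-2}d)\,\omega\,\Theta(x_1)\lesssim N^{-\delta}\omega\,\Theta(x_1).
\]
By Lemma \ref{lem:D} and \eqref{omega}, the terms with $q=0$ are small, apart from $c\,\Xi$. For $q\ge1$ the lemma applies with $\mu=N^{O(\delta)}\omega\mathbf 1_{d\le R\log^2N}$ and gives $\Lambda^CN^{-1/6+O(\delta)}$.
\end{proof}

Let $\mathcal H$ be the finite list consisting of $E_4,\dots,E_7$ and the kernels of Lemma \ref{lem:cross} multiplied by $-2$. For $mh\in\mathcal H$ with variables $x_S$, define
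\[
y=-F_S^{-1}\int_0^{R'^2}e^{-tH_S}(F_Sh)\,dt,\qquad\tilde h=F_S^{-1}e^{-R'^2H_S}(F_Sh),
\]
and put $G_3=\sum_{\mathcal H}X_{my}$. Since $H_S(F_Sy)=F_S(\tilde h-h)$,
\begin{equation}\label{y-eq}
-\Delta y-2\nabla\log F_S\cdot\nabla y=\tilde h-h-y\sum_{B\subset S}E_B .
\end{equation}
Domination by $e^{t\Delta}$ shows that $y$ and $\tilde h$ are $\bar R$-local and gives the first bound in
\begin{equation}\label{y-bd}
\|y\|_\infty+\tn y\le N^{-2/3+O(\delta)},\qquad\tn{\nabla y}\le N^{-1/3+O(\delta)},\qquad\|\nabla y\|_\infty\le1 .
\end{equation}
For the second bound, test \eqref{y-eq} against $F_S^2y$. For the third, and for the locality of $\nabla y$, apply the interior gradient estimate to $F_Sy$ on the scale $N^{-1/2}$.

\begin{lemma}\label{lem:corr}
We have $\nabla G_3\cdot\nabla\simeq0$, $\nabla\Re G_3\cdot\nabla\simeq0$, and
\[
\sum_{\mathcal H}X_{mh}-\Delta G_3-\nabla G_3\cdot\nabla(2G_1+2G_2+G_3)-i\partial_tG_3\simeq X_{w_4},
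\]
where $w_4=\mathbf 1_{\beta=1/2}\frac23c_VN^{-1/2}|u|^6$.
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{y-bd} and Lemma \ref{lem:D}, with $\mu=N^{O(\delta)}(|y|+|\nabla y|)$.

Consider $-\Delta(my)$ together with the products $-2\nabla g_A\cdot\nabla(my)$ for $A\subset S$. The gradient of $m(\bar x)$ is orthogonal to the gradients of translation invariant functions. By \eqref{y-eq}, these terms equal $m(\tilde h-h)$ up to a kernel bounded by $N^{O(\delta)}|y|$. The same bound holds for $\partial_t(my)$.

If $A\not\subset S$, we integrate first over a variable in $A\setminus S$, using \eqref{g-all}. This gives
\[
\tn{\nabla g_A\cdot\nabla(my)}\le N^{1/4}N^{-1/3+O(\delta)}.
\]
At most seven variables are confined only on the scale $\bar R$, so $\fm$ is also at most $N^{-1/12+O(\delta)}$. The kernels in $\nabla G_3\cdot\nabla G_3$ have $\fm\le N^{-1/3+O(\delta)}$ by \eqref{local} and \eqref{y-bd}. So do those in $\nabla G_3\cdot\nabla G_2$, by \eqref{attach} and $|\nabla\gamma|\le C\sum\mu_\rho$. By Lemma \ref{lem:W}(a), the left side is therefore $\simeq\sum_{\mathcal H}X_{m\tilde h}$.

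Since $|\tilde h|\le Ce^{R'^2\Delta}|h|$, Young's inequality gives
\[
\fm_j(\tilde h)\le C(NR'^3)^{-(j-1)/2}\fm_1(h).
\]
Thus $\fn(m\tilde h)$ is small unless $h=E_4$. In that case $\fm_1(\tilde h)\lesssim1$, and $\fm_j(\tilde h)$ is small for $j\ge2$. We have $\ip F_S\tilde h=\ip F_Sh\,e^{-R'^2H_S}1$, and both $F_S$ and $e^{-R'^2H_S}1$ equal $1+O(\sum_e\omega_e)$. By the Cauchy--Schwarz inequality,
\[
N^3\Big|\ip\tilde h-\ip h\Big|\le CN^3\sum_e\ip(|h|+|\tilde h|)\,\omega_e\le N^{-1+O(\delta)}.
\]
With \eqref{masses} and the locality of $\tilde h$, this shows that $N^{1/2}\|w_{\tilde h}-w_4\|_\infty$ is small. Lemma \ref{lem:W}(a) and (c) complete the proof.
\end{proof}

\subsection{The transformed equation}
Put $G=\sum_{j=1}^3(G_j-\E G_j)$. For fixed $N$, the functions $G,\nabla G,\Delta G,\partial_tG$ are bounded.

\begin{lemma}[Transformed equation]\label{lem:res}
There is a continuous complex function $\mathcal E(t)$, independent of $\Phi_0$, such that
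\[
\|e^{-G}(H_N-i\partial_t-\mathcal E)e^G\Xi\|\le C\Lambda^{-1/2}.
\]
Moreover, $\|(\nabla\Re G\cdot\nabla-\mathcal X)\Xi\|\le C\Lambda^{-1/2}$ for a function $\mathcal X$ with $|\mathcal X|\le N^4$.
\end{lemma}

\begin{proof}
With $\cV=\sum_eW_e$,
\[
e^{-G}(H_N-i\partial_t)e^G=-\Delta-i\partial_t+\cV-\Delta G-\nabla G\cdot\nabla G-i\partial_tG-2\nabla G\cdot\nabla .
\]
By \eqref{moebius},
\[
\cV-\Delta G_1-|\nabla G_1|^2=\sum_{k=3}^MX_{E_k}-\sum_{|A\cup B|>M}\nabla g_A\cdot\nabla g_B .
\]
The kernels in the last sum are $\lesssim N$ and $2R\log^2N$-local, so they have $\fm\lesssim N^{3/2}\nu^{M/2}$. For $k\ge8$, $\fm(E_k)\lesssim\nu^{1/2}$ by \eqref{g-4}. All these terms are $\simeq0$. Using $E_3-\Delta\gamma=N^{-2}v'$ and Lemmas \ref{lem:soft}--\ref{lem:corr}, we obtain
\[
e^{-G}(H_N-i\partial_t)e^G\simeq-\Delta-i\partial_t+X_{N^{-2}v'}+X_{w_4},
\]
where $w_4=0$ if $\beta<1/2$.

Let $w'=w_h$ for $h=N^{-2}v'$. We claim that $N^{1/2}\|w'+w_4-w\|_\infty$ is small. By \eqref{vanish}, we may replace $v'$ by $N^2E_3$ in $w'$. For $\beta\le1/3$ the claim then follows from $\ip|V_N-v|\le C\lambda\le CN^{-2/3}$. For $\beta>1/3$, the first moments of $E_3$ and $v$ vanish by permutation symmetry. Taylor expansion of $|u|^2$ thus leaves errors $O(R^2)$, and the claim follows from \eqref{masses}.

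Lemma \ref{lem:W} now gives
\[
(X_{N^{-2}v'}+X_{w_4}-X_w-c)\Xi=U_N^*\bK_{v'}\Phi'+O(\Lambda^{-1}).
\]
On the other hand, the product rule and the equations for $u$ and $\Phi'$ give the exact identity
\[
(-\Delta+X_w-i\partial_t)\Xi=-U_N^*\bK_{v'}\Phi' .
\]
Adding these proves the first bound. The second is contained in Lemmas \ref{lem:soft}--\ref{lem:corr}, with $\mathcal X=X_{h^\sharp}+c$. The size of $c$ is controlled by Lemma \ref{lem:D}.
\end{proof}

\section{Proof of Theorems \ref{thm:sub} and \ref{thm:GP}}\label{sec:main}

Let $\bP$ be the measure $|\Xi|^2dx$, whose total mass is $1+O(N^{-\infty})$. Put $L=\frac1{100}\log\Lambda$.

\subsection{Step 1: Upper tail of $G$}
We claim that
\begin{equation}\label{tail}
\bP(\Re G>L)\lesssim N\nu^{M/2}.
\end{equation}
By Lemma \ref{lem:W}(b), \eqref{gamma-n}, \eqref{local} and \eqref{y-bd}, the event $|G_2-\E G_2|+|G_3-\E G_3|>1$ has probability $O(N^{-\infty})$. It remains to treat $G_1$.

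Join two particles if their distance is at most $R\log N$, and call the connected components clusters. Let $Z_1$ be the sum of $\log F_S$ over the clusters $S$ with $|S|\le M$. Assign each cluster to the cube containing its centre of mass. Then $Z_1$ satisfies the assumptions of Lemma \ref{lem:exp}.

Let $\chi_k$ be the indicator function of $d\le2R\log^2N$ for $k$ points. The sets $S$ that meet two clusters contribute negligibly to $G_1$, by the locality argument in Lemma \ref{lem:hard}. A set contained in a cluster of more than $M$ particles can be enlarged to a set counted by some $\chi_k$ with $M<k\le2M$. Up to negligible terms, therefore,
\[
|G_1-Z_1|\le C\sum_{M<k\le2M}X_{\chi_k}.
\]
The right side has expectation $\lesssim N\nu^{M/2}$ under $\bP$, by Lemma \ref{lem:W}(a), and also under the Poisson law. In addition,
\[
|\E^{\rm P}G_1-\E G_1|\le CN^{-1/2}\sum_k\fm_1(g_k)=o(1).
\]
Hence $G_1-\E G_1=Z_1-\E^{\rm P}Z_1+o(1)$ outside an event of probability $\lesssim N\nu^{M/2}$. Lemma \ref{lem:exp} with large $q$ gives $\bP(Z_1-\E^{\rm P}Z_1>L/2)=O(N^{-\infty})$. This proves \eqref{tail}.

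\subsection{Step 2: The approximate solution}
Let $\xi=\zeta(\Re G-L)$ and $\Psi=\xi e^G\Xi$. Then $|\xi e^G|\le C\Lambda^{1/100}$, and
\begin{align*}
(H_N-i\partial_t-\mathcal E)\Psi={}&\xi\,(H_N-i\partial_t-\mathcal E)e^G\Xi
-e^G(\Delta\xi+i\partial_t\xi+2\nabla\xi\cdot\nabla G)\Xi\\
&-2e^G\zeta'(\Re G-L)\,\nabla\Re G\cdot\nabla\Xi .
\end{align*}
By Lemma \ref{lem:res}, the first term is $O(\Lambda^{-1/3})$, and we may replace $\nabla\Re G\cdot\nabla$ by $\mathcal X$ with the same error. The rest is supported on $\{L<\Re G\le L+2\}$. By \eqref{g-all}, \eqref{gamma}, \eqref{y-eq} and \eqref{y-bd}, it is bounded there by
\[
N^{C_0}\Big(1+\sum_{k\le M}X_{\chi_k}\Big)^2|\Xi|,
\]
with an absolute constant $C_0$. Lemma \ref{lem:W}(b) and \eqref{local} give $\|X_{\chi_k}^p\Xi\|\lesssim N^p$. By \eqref{tail} and the Cauchy--Schwarz inequality, the norm of the rest is $\lesssim N^{C_0+2}(N\nu^{M/2})^{1/4}$. This is small if $C_1$ is large enough. Thus
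\[
\|(H_N-i\partial_t-\mathcal E)\Psi\|\le C\Lambda^{-1/3}.
\]

By \eqref{omega}, \eqref{g-3}, \eqref{g-4}, \eqref{gamma-n}, \eqref{y-bd} and Lemma \ref{lem:W}(a), we have $\|G\Xi\|\le C$. So $|G|\le C'$ with probability at least $1/2$, and $\|\Psi\|\ge c>0$. The vector $\widetilde\Psi=e^{-i\int_0^t\mathcal E}\Psi$ therefore satisfies
\[
\|(H_N-i\partial_t)\widetilde\Psi\|\le C\Lambda^{-1/3}\|\widetilde\Psi\|.
\]
Since $H_N$ is self-adjoint, $\|\widetilde\Psi(t)\|=\|\widetilde\Psi(0)\|(1+O(\Lambda^{-1/3}))$. Duhamel's formula gives
\begin{equation}\label{duhamel}
\Big\|e^{-itH_N}\frac{\Psi(0)}{\|\Psi(0)\|}-e^{-i\int_0^t\Re\mathcal E}\frac{\Psi(t)}{\|\Psi(t)\|}\Big\|\le C\Lambda^{-1/3}.
\end{equation}

\subsection{Step 3: Conclusion}
Put $Z=0$ if $\beta<1/2$, and $Z=\log\cJ_N-\E\log\cJ_N$ if $\beta=1/2$. We first show that
\begin{equation}\label{GZ}
\|(G-Z)\Xi\|\le C\Lambda^{-1/2}.
\end{equation}
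By the bounds used for $\|G\Xi\|$, only $g_3$ needs attention. If $\beta<1/2$, then $\fm(g_3)$ is small by \eqref{omega}. If $\beta=1/2$, the kernel $g_3-\mathbf 1_{d\le N^{-1/3}}\log f_N$ is $N^{-1/3}$-local and bounded by $CN^{-2}R^{-4}$. Its norm $\fm$ is thus at most $N^{-1/6+O(\delta)}$. This proves \eqref{GZ}.

Lemma \ref{lem:exp} applies to $\log\cJ_N$, whose two means $\E$ and $\E^{\rm P}$ differ by $o(1)$. Hence $\bP(Z>L)=O(N^{-\infty})$ and $\|e^{2Z}\Xi\|\le CN^{1/4}$. Where $\Re G\le L$ and $Z\le L$, we have $|\xi e^G-e^Z|\le e^L|G-Z|$. On the complement we use \eqref{tail} and the Cauchy--Schwarz inequality. It follows that
\[
\|\Psi-e^Z\Xi\|\le C\Lambda^{-1/3}.
\]
Finally, let $\psi=\Xi-e^{-i\vartheta}U_N^*\Phi$. By H\"older's inequality and Lemmas \ref{lem:B}(a) and \ref{lem:exp},
\[
\|e^Z\psi\|\le\|e^{qZ}\psi\|^{1/q}\|\psi\|^{1-1/q}\le CN^{1/(4q)}\Lambda^{-(1-1/q)/8}\le C\Lambda^{-1/10}
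\]
for large $q$. Therefore
\begin{equation}\label{final}
\|\Psi-e^{-i\vartheta}e^ZU_N^*\Phi\|\le C\Lambda^{-1/10}.
\end{equation}
Insert this into \eqref{duhamel} and recall that $\|\Psi\|\ge c$. We obtain both theorems for $\Phi_0\in\cD$, with
\[
\alpha=\varepsilon/10,\qquad \theta_N(t)=-\vartheta(t)-\int_0^t\Re\mathcal E .
\]
This phase does not depend on $\Phi_0$. The difference in Theorem \ref{thm:sub} is linear in $\Phi_0$ and bounded by $2\|\Phi_0\|$. So the convergence extends from $\cD$ to all of $\cF_+(0)$. \qed

\section{Proof of Theorem \ref{thm:opt}}\label{sec:opt}

\textbf{Part (i).} By density we may take $\Phi_0\in\cD$. Lemma \ref{lem:H} and the first bound in Lemma \ref{lem:B}(a) also hold for $u^\circ$ and $\Phi^\circ$, with the same proofs.

Since $1-f_\lambda=\lambda(-\Delta)^{-1}(Vf_\lambda)$ and $f_\lambda\ge c$, the number $b_N=\frac12\ip V_N(1-f_N)$ lies between $c\lambda$ and $C\lambda$. Gronwall's inequality gives $\|u^\circ-u\|_{H^2}\le C\lambda t$. The two equations then give, in $L^2$,
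\[
u^\circ(t)-u(t)=-it\,b_N|u_0|^4u_0+O(\lambda t(t+\ell)).
\]
The function $|u_0|^4u_0$ is not a multiple of $u_0$, because $|u_0|$ is continuous and vanishes at infinity. Hence $r=\|Q(t)u^\circ(t)\|\ge c\lambda t$ for small fixed $t>0$ and large $N$.

The operator $O=|u^\circ\rangle\langle u^\circ|-|u\rangle\langle u|$ has norm $r$. Its expectations in $u^\circ$ and $u$ are $r^2$ and $-r^2$. Put $\psi=U_N^*\Phi(t)$ and $\psi^\circ=U_N^{\circ*}\Phi^\circ(t)$. Each has a bounded expected number of excitations relative to its own condensate, so
\[
\|(\dG(O)+Nr^2)\psi\|+\|(\dG(O)-Nr^2)\psi^\circ\|\le C\sqrt N\,r .
\]
It follows that $|\langle\psi^\circ,\psi\rangle|\le C/(\sqrt Nr)=O(N^{3/2-4\beta})$, which tends to zero for $\beta>3/8$. Theorem \ref{thm:sub} concludes the proof.

\medskip\noindent
\textbf{Part (ii).} Write $\log\cJ_N=X_h$, with $h=\mathbf 1_{d\le N^{-1/3}}\log f_N$. By Lemma \ref{lem:W}(b), \eqref{local} and \eqref{omega}, all moments of $Z$ under $\bP$ are bounded. Suppose that the distance tends to zero along a subsequence. By Step 3, $Z-\log\|e^Z\Xi\|$ then tends to zero in probability. Consequently the variance of $Z$ tends to zero.

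On the other hand, Lemma \ref{lem:D} and \eqref{omega} give $Z\Xi=T_{30}+o(1)$ and
\[
\langle\Xi,T_{30}\rangle=\overline{\langle\Xi,T_{03}\rangle}=o(1).
\]
For a homogeneous polynomial $B^*$ in the creation operators, normal ordering gives $BB^*\ge\|B^*\Omega\|^2$. Thus
\[
\liminf\|T_{30}\|^2\ge\lim\frac{N^3}6\|Q^{\otimes3}(h\,u^{\otimes3})\|_2^2=\frac16\int|\varphi(t)|^6\ip|\log f_1|^2>0 .
\]
Here $\varphi$ is the limit of $u$ from Lemma \ref{lem:H}. The projections drop out of the limit because $\fm_1(h)$ and $\fm_2(h)$ are small. So the variance is bounded below, a contradiction. \qed

\end{document}
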